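# True Condensation without a BKT Phase in an Interacting Two-Dimensional Exciton Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Valley-polarized excitons in a monolayer semiconductor disperse linearly at small momentum. Mean-field and vortex arguments have predicted that they form a true condensate, separated from the normal gas by a phase with quasi-long-range order. We study the interacting continuum gas in the lower exciton branch without further approximation. For a bounded short-range repulsion of any fixed strength, we prove Bose-Einstein condensation at low density and nonzero temperature in the thermodynamic limit. The critical temperature is asymptotic to the ideal-gas value $A\sqrt{12n/\pi}$, where $A$ is the slope of the dispersion and $n$ is the density. We also prove that, at every density, temperature and coupling, coherence cannot decay as $r^{-\eta}$ with $0<\eta<1/3$. This excludes an intermediate Berezinskii-Kosterlitz-Thouless phase. Both results follow from one inequality, which bounds the condensate of an arbitrarily large system by the coherence in a single finite block.

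---

Thermal phase fluctuations forbid Bose-Einstein condensation (BEC) in a uniform two-dimensional (2D) gas with parabolic dispersion [1]. Such a gas instead has a Berezinskii-Kosterlitz-Thouless (BKT) phase, where coherence decays as $r^{-\eta}$ with $\eta\le1/4$ [2].

Excitons in monolayer transition metal dichalcogenides can avoid this restriction, because electron-hole exchange adds a term linear in momentum to their energy [3]. Chen, Huang and Zhu [4] observed that a valley Zeeman energy makes the lowest branch linear, so that the ideal gas condenses. They included interactions within Hartree-Fock-Bogoliubov-Popov theory. By interpolating between two limits, they also proposed a quasi-long-range ordered phase between the condensate and the normal gas. Glazov and İmamoğlu [5] later found a related mechanism in excitonic insulators. Both treatments of the interacting system expand around an assumed condensate.

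Linear dispersion corresponds to $1/r^3$ hopping, for which more is known on lattices. Order has been proved for classical rotors [6] and reflection-positive spin models [7], and spin-wave theory predicts it for dipolar quantum magnets [8]. For hard-core bosons, reflection positivity requires half filling. A renormalization-group analysis of the classical XY model predicts that $1/r^3$ couplings leave no BKT phase [9].

In the continuum, the recent results concern three or more dimensions. OpenAI [10] proved BEC in the dilute 3D gas, with a uniform condensate fraction for $T\le n^2$, far below the expected critical temperature $\sim n^{2/3}$. A preprint of Sütő [11] states condensation at high density for positive, positive-definite potentials. The transition itself remains open [12].

Here we prove condensation for the interacting 2D gas and locate the transition. The results are as follows. (i) Coherence in one block, above an explicit threshold, implies long-range order. (ii) The dilute gas has a finite condensate fraction below any fixed fraction of the ideal critical temperature $T_0$, and $T_{\rm BEC}/T_0\to1$. (iii) At arbitrary density, the transition tends to $T_0$ at weak coupling. (iv) There is no BKT phase for any nonzero Zeeman energy. To our knowledge, the asymptotic critical temperature has not been proved before for any gapless continuum Bose gas with a fixed pair potential.

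***Exciton dispersion and long-range hopping.*** We set $k_B=1$ and $\beta=1/T$. Measured from its minimum, the lower branch of Ref. [4] is

$$
\epsilon(Q)=\frac{\hbar^2Q^2}{2m}+w(Q),\qquad w(Q)=AQ+\delta-\sqrt{A^2Q^2+\delta^2},\tag{1}
$$

with Zeeman energy $0<\delta\le\infty$. On a torus of side $L$ we study

$$
H=\sum_{\boldsymbol Q}[\epsilon(Q)-\mu]\hat n_{\boldsymbol Q}+V,\qquad V=\sum_{i<j}v(\boldsymbol x_i-\boldsymbol x_j).\tag{2}
$$

This is the one-component description that Ref. [4] uses for vortices and the superfluid transition. For $\delta=\infty$, where $w=AQ$, it is the two-valley Hamiltonian restricted to one valley.

The potential $v\ge0$ is even, bounded and of finite range, with $v\ge v_0>0$ for $|\boldsymbol x|<a$. Its integral $g$ corresponds to the contact coupling of Ref. [4]. Averages are taken in the exact grand-canonical state $\rho\propto e^{-\beta H}$, with $\mu$ chosen for each $L$ to give mean density $n$. We write

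$$
\gamma(\boldsymbol x)=\langle\psi^\dagger(\boldsymbol x)\psi(0)\rangle,\qquad N_0=\langle\hat n_{0}\rangle,\qquad n_0=\liminf_{L\to\infty}N_0/L^2 .
$$

Let $\kappa=\delta/A$. The identity

$$
\sqrt{Q^2+\kappa^2}-\kappa=\frac1{\sqrt{4\pi}}\int_0^\infty\frac{ds}{s^{3/2}}\,e^{-\kappa^2s}\big(1-e^{-sQ^2}\big)
$$

gives $w(Q)=\int d^2r\,J(r)(1-\cos\boldsymbol Q\cdot\boldsymbol r)$, with hopping amplitude

$$
J(r)=\frac{A}{8\pi^{3/2}}\int_0^\infty\frac{ds}{s^{5/2}}\big(1-e^{-\kappa^2s}\big)e^{-r^2/4s}
=\frac{A}{2\pi r^3}\big[1-(1+\kappa r)e^{-\kappa r}\big].\tag{3}
$$

Thus $J$ is positive and decreasing, and $J(r)\ge A/(4\pi r^3)$ for $\kappa r\ge2$. Since $J\ge0$, the operator $\epsilon$ generates a Brownian motion with jumps. By the Trotter formula, $e^{-\beta H}$ then has a nonnegative kernel in position space. Hence $0\le\gamma\le n$, and $N_0$ is the largest eigenvalue of the one-body density matrix.

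***Non-interacting gas as a reference.*** Let $n_B(E)=1/(e^{\beta E}-1)$. The ideal gas has critical density $n_c(T)=(2\pi)^{-2}\int d^2Q\,n_B(\epsilon)$, and $T_0(n)$ is defined by $n_c(T_0)=n$. The ratio $\epsilon(Q)/Q$ is bounded below by a positive constant and tends to $A$ as $Q\to0$. Dominated convergence therefore gives, at low temperature and density,

$$
n_c(T)\simeq\frac{\pi T^2}{12A^2},\qquad T_0(n)\simeq A\sqrt{12n/\pi}.\tag{4}
$$

Let $n_{\rm id}(\mu)$ be the ideal density at $\mu<0$ on the same torus. We need three comparisons of a standard kind, which are proved in the Supplemental Material.

**Lemma 1.** (a) If $0\le d(Q)\le\alpha\epsilon(Q)$ with $\alpha<1$, then

$$
\langle V\rangle+\sum_{\boldsymbol Q}d(Q)\langle\hat n_{\boldsymbol Q}\rangle\le gn^2L^2+\sum_{\boldsymbol Q\ne0}d(Q)\,n_B\big((1-\alpha)\epsilon(Q)\big).
$$

(b) If $\mu<0$, then $n\le n_{\rm id}(\mu)$ and $N_0\le n_B(-\mu)$.

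(c) Let $\mu_1<0$ and $n_1=n_{\rm id}(\mu_1)$. If $n_1-2gn_1^2/|\mu_1|>n$, then $\mu<\mu_1/2$.

By (b), $\mu$ stays bounded below as $L\to\infty$. If $T<T_0$, then $\mu\ge-T$ for large $L$.

***Phase locking of neighboring blocks.*** The main step is to show that hopping between two blocks aligns their phases. If it did not, we could measure the relative phase, twist the hopping to match it, and lower the free energy. For bosons no twist can do this.

Let $f_1,f_2\ge0$ be normalized orbitals of finite kinetic energy, with $f_1f_2=0$ and $f_i^2\le F$. Suppose both are supported in a common set of diameter $D$, and put $t=J(D)/F$. Let $b_1,b_2$ be their annihilation operators and $|z\rangle=|z_1,z_2\rangle$ their coherent states. We write $\mathbb E$ for the average over the Husimi density $\pi^{-2}{\rm Tr}\langle z|\rho|z\rangle$, where the trace runs over all other modes. The phase mismatch is

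$$
M=|z_1z_2|-{\rm Re}\,\bar z_1z_2\ge0 .
$$

**Lemma 2.** For every integer $K\ge2$,

$$
\mathbb EM\le\frac{\Delta+T\ln K}{2t}+\frac{\pi^2}{2K^2}\,\mathbb E|z_1z_2|,\tag{5}
$$

where $\Delta=\sum_i\langle f_i|\epsilon-\mu|f_i\rangle+4gn+2gF$.

*Proof.* *Step 1: twisting.* Define

$$
H'=H+t(b_1^\dagger b_2+{\rm H.c.}),\qquad H_\theta=H'-t(e^{i\theta}b_1^\dagger b_2+{\rm H.c.}).
$$

Split the bounded piece $J(D)\mathbf 1_{r\le D}$ off $J$. The remainder is nonnegative, so together with the parabolic term it has a nonnegative heat kernel. Since $tf_1(\boldsymbol x)f_2(\boldsymbol y)\le J(D)$, the piece split off and the added $t$ term combine into a constant minus a bounded one-body operator with nonnegative kernel. By the Trotter formula, $e^{-sH'}$ has a nonnegative kernel.

In each particle-number sector, expand ${\rm Tr}\,e^{-\beta H_\theta}$ in a Dyson series around $H'$. Each term is a nonnegative number, independent of $\theta$, times an integer power of $e^{i\theta}$. The grand potentials therefore satisfy

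$$
\Omega(H_\theta)\ge\Omega(H)\quad\text{for all }\theta.\tag{6}
$$

This is Simon's diamagnetic inequality [13], applied to a rank-two part of the hopping.

*Step 2: measuring.* Project the two modes onto coherent states. Averaged over outcomes, the resulting state is

$$
\rho'=\int\frac{d^4z}{\pi^2}\,|z\rangle\langle z|\otimes\langle z|\rho|z\rangle
=\int\frac{d^4u}{\pi^2}\,e^{-|u|^2}\,\mathcal D(u)\rho\,\mathcal D(u)^\dagger,\tag{7}
$$

where $\mathcal D(u)$ displaces $b_i$ by $u_i$. The two expressions agree because, in the Heisenberg picture, both channels map $\mathcal D(\xi)$ to $e^{-|\xi|^2}\mathcal D(\xi)$. The second is a mixture of unitaries, so the entropies obey $S(\rho')\ge S(\rho)$.

The displacement adds to $\psi$ a complex Gaussian field with covariance $P_{xy}=\sum_if_i(\boldsymbol x)f_i(\boldsymbol y)$. Hence

$$
\begin{aligned}
{\rm Tr}(\rho'-\rho)H={}&\sum_i\langle f_i|\epsilon-\mu|f_i\rangle\\
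&+\iint v(\boldsymbol x-\boldsymbol y)\Big[nP_{xx}+\gamma(\boldsymbol x-\boldsymbol y)P_{xy}+\tfrac12\big(P_{xx}P_{yy}+P_{xy}^2\big)\Big].
\end{aligned}
$$

We have $\gamma\le n$, $P_{xy}^2\le P_{xx}P_{yy}$, $P_{xx}\le F$ and $\int P_{xx}=2$. The three interaction terms are thus at most $2gn$, $2gn$ and $2gF$, and the energy rises by at most $\Delta$.

*Step 3: matching the twist to the outcome.* Divide the values of $\arg(\bar z_1z_2)$ into $K$ equal sectors with centers $-\theta_j$. Restricting the first integral in Eq. (7) to these sectors gives $\rho'=\sum_jp_j\rho_j$. The entropy of mixing is at most $\ln K$ [14], so

$$
\sum_jp_jS(\rho_j)\ge S(\rho)-\ln K .
$$

Use $\rho_j$ as a trial state for $H_{\theta_j}$. Equation (6) and the Gibbs variational principle give

$$
\begin{aligned}
\Omega(H)&\le\sum_jp_j\big[{\rm Tr}\,\rho_jH_{\theta_j}-TS(\rho_j)\big]\\
&\le\Omega(H)+\Delta+T\ln K+2t\,\mathbb E\big[{\rm Re}\,\bar z_1z_2-\cos(\pi/K)|z_1z_2|\big].
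\end{aligned}
$$

Equation (5) follows from $1-\cos x\le x^2/2$. ∎

The measurement adds only two particles on average, however large the blocks are. The small cost of treating a few modes classically also underlies the justification of Bogoliubov's $c$-number substitution [15].

***Condensation criterion.*** On the block $B=[0,R]^2$ take the orbital

$$
f=\frac2R\sin\frac{\pi x}{R}\sin\frac{\pi y}{R},
$$

and let $\hat N_f$ be its occupation number. Define the energy

$$
W=T[1+\ln(1+nR^2)]+\max(-\mu,0)+gn+\frac AR+\frac{g+\hbar^2/m}{R^2}.
$$

**Theorem 1.** Let $R\ge A/\delta$ and $L=2^pR$, with $p$ a positive integer. For all $n$ and $T>0$,

$$
\sqrt{\frac{N_0+1}{L^2}}\ \ge\ \frac{\langle\hat N_f^{1/2}\rangle}{R}-400\sqrt{\frac{W}{AR}}.\tag{8}
$$

*Proof.* We double the blocks repeatedly, following the scheme that Dyson introduced for long-range Ising chains [16]. Tile the torus with copies of $B$ and merge them in pairs, alternately along $x$ and $y$. A rectangle of level $k$ has area $R_k^2=2^kR^2$. Its orbital is the normalized sum of the $2^k$ translates of $f$ that it contains.

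Let $z$ be the Husimi variable of this orbital and put $m_k=\mathbb E|z|/R_k$. By translation invariance, $m_k$ is the same for all rectangles of level $k$.

Apply Lemma 2 to two rectangles of level $k$ that are about to merge. Their orbitals have $\int|\nabla f_i|^2=2\pi^2/R^2$. Since $w\le AQ$,

$$
\langle f_i|\epsilon|f_i\rangle\le\frac{\pi^2\hbar^2}{mR^2}+\frac{\sqrt2\,\pi A}{R}.
$$

We may take $F=4/R_k^2$ and $D=\sqrt5R_k$, so Eq. (3) gives $t\ge A/(600R_k)$.

The occupation of an orbital cannot exceed the number of particles in its support. Hence $\mathbb E|z_1z_2|\le1+nR_k^2$. Choose $K=\lceil\pi(1+nR_k^2)^{1/2}\rceil$. Then the last term of Eq. (5) is at most $1/2$, and $\Delta+T\ln K\le(20+0.35k)W$. Since $R_kW/A\ge1$,

$$
\mathbb EM\le(6001+105k)\,R_kW/A.\tag{9}
$$

The merged orbital is $(f_1+f_2)/\sqrt2$. Coherent states are covariant under unitary mixing of modes, so its Husimi variable is $(z_1+z_2)/\sqrt2$. The identity $(|z_1|+|z_2|)^2=|z_1+z_2|^2+2M$ implies

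$$
|z_1+z_2|\ge|z_1|+|z_2|-\sqrt{2M}.
$$

Taking averages and using Eq. (9),

$$
m_{k+1}\ge m_k-\frac{\sqrt{\mathbb EM/2}}{R_k}\ge m_k-\Big(55+\frac k2\Big)2^{-k/4}\sqrt{\frac W{AR}}.\tag{10}
$$

The numerical coefficients sum over $k\ge0$ to less than $400$.

At the top level $R_{2p}=L$. No orbital has occupation above $N_0$, so $m_{2p}^2\le(N_0+1)/L^2$. At the bottom level, the distribution of $|z|$ depends only on the occupation probabilities. For occupation $j$ its mean is $\Gamma(j+\frac32)/\Gamma(j+1)\ge\sqrt j$. Thus $m_0\ge\langle\hat N_f^{1/2}\rangle/R$, which proves Eq. (8). ∎

The convergence in Eq. (10) is where the dispersion matters. For hopping $r^{-2-\nu}$, the loss per step would scale as $R_k^{(\nu-2)/2}$ up to a logarithm. This is summable precisely when $\nu<2$.

Two estimates of the block occupation will be used with Eq. (8). First, for $Q\le1/R$ the Fourier transform of $f$ has modulus at least $\cos(1/\sqrt2)\int f\ge6R/\pi^2$. So, for any $q\le1/R$,

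$$
\frac{\langle\hat N_f\rangle}{R^2}\ge\frac1{3L^2}\sum_{Q\le q}\langle\hat n_{\boldsymbol Q}\rangle.\tag{11}
$$

Since $\epsilon$ is increasing, Lemma 1(a) applies to $d=\alpha\epsilon(q)\mathbf 1_{Q>q}$ and bounds the density above momentum $q$. For fixed $q>0$ and $0<\alpha<1$, we obtain as $L\to\infty$

$$
\frac{\langle\hat N_f\rangle}{R^2}\ge\frac13\left[n-n_c\Big(\frac T{1-\alpha}\Big)-\frac{gn^2}{\alpha\epsilon(q)}\right]-o(1).\tag{12}
$$

Second, let $\hat N_B$ count the particles in $B$. It commutes with $\hat N_f$, and $\hat N_f\le\hat N_B$. For $R\ge a$, divide $B$ into at most $9R^2/a^2$ equal cells of side at most $a/2$. Each pair of particles in a cell contributes at least $v_0$ to $V$, and $\langle V\rangle\le gn^2L^2$ by Lemma 1(a). The Cauchy-Schwarz inequality over cells gives

$$
\langle\hat N_B^2\rangle\le\Xi R^4,\qquad\Xi=9\,(n+2gn^2/v_0)/a^2.
$$

Hölder's inequality $\langle\hat N_f\rangle\le\langle\hat N_f^{1/2}\rangle^{2/3}\langle\hat N_f^2\rangle^{1/3}$ then yields

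$$
\frac{\langle\hat N_f^{1/2}\rangle}{R}\ge\Xi^{-1/2}\left(\frac{\langle\hat N_f\rangle}{R^2}\right)^{3/2}.\tag{13}
$$

Given any $R_*$, every large $L$ equals $2^pR$ for some $R\in[R_*,2R_*)$. The dyadic condition in Theorem 1 therefore places no restriction on the system sizes.

***Critical temperature of the interacting gas.*** In the following theorem, $L\to\infty$ is always taken first.

**Theorem 2.** Fix $A$, $m$, $\delta$ and $v$.

(a) *Dilute gas.* There is a constant $c>0$ such that, for each $0<\tau<1$ and all sufficiently small $n$,

$$
n_0\ge c\,(1-\tau^2)^3\,n\qquad\text{for all }0<T\le\tau T_0(n).\tag{14}
$$

For each $\tau>1$ and all sufficiently small $n$, $N_0$ stays bounded as $L\to\infty$ whenever $T\ge\tau T_0(n)$.

(b) *Weak coupling.* Fix any $n$ and $T>0$, and replace $v$ by $\lambda v$. If $T<T_0(n)$, then $\liminf_{\lambda\to0^+}n_0>0$. If $T>T_0(n)$, then $N_0$ stays bounded for all sufficiently small $\lambda$.

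One may define $T_{\rm BEC}$ as the supremum of the condensed temperatures or as the infimum of the uncondensed ones. With either definition, part (a) gives

$$
T_{\rm BEC}=A\sqrt{12n/\pi}\,[1+o(1)]\qquad(n\to0).\tag{15}
$$

*Proof of (b).* Let $T<T_0$. Choose $\alpha$ so that $G=[n-n_c(T/(1-\alpha))]/6$ is positive. The constant $\Xi$ does not depend on $\lambda$, and $W=O(\ln R)$ uniformly for $\lambda\le1$. Choose $R_*$ so large that the last term of Eq. (8) is below $\frac12G^{3/2}\Xi^{-1/2}$ for $R\ge R_*$.

With $q=1/(2R_*)$, Eq. (12) gives $\langle\hat N_f\rangle\ge GR^2$ for small $\lambda$ and large $L$. Equations (8) and (13) then give $n_0\ge G^3/(4\Xi)$.

If $T>T_0$, choose $\mu_1<0$ whose infinite-volume ideal density exceeds $n$. For small $\lambda$ and large $L$, Lemma 1(c) gives $\mu<\mu_1/2$. Lemma 1(b) then bounds $N_0$.

*Proof of (a), low temperature.* Measure lengths in units of $a$. Constants may depend on $A$, $m$, $\delta$ and $v$. Put

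$$
s=1-\tau^2,\qquad R_*=n^{-3/4},\qquad q=1/(2R_*),
$$

and choose $\alpha>0$ with $\tau^2/(1-\alpha)^2\le1-3s/4$. The interaction term in Eq. (12) is $O(n^{5/4})$. By Eq. (4), for small $n$ and large $L$,

$$
\langle\hat N_f\rangle\ge snR^2/6.\tag{16}
$$

We must show that this occupation does not come from rare, very dense blocks. Equation (13) is too weak for this at low density. Tile the torus with cells of side $\ell$, and let $\hat N_{\rm sh}$ count the particles that share their cell with another particle. The Supplemental Material proves that

$$
\langle\hat N_{\rm sh}\rangle\le C_1\ell^2n^2L^2\qquad\text{for }n^{-1/3}\le\ell\le n^{-1/2},\tag{17}
$$

when $T\le T_0$, $n$ is small and $L$ is large. Here $C_1\ge1$ is independent of $\ell$, $n$ and $T$.

Set $\ell_*^2=s/(24C_1n)$, and choose an integer $j$ with $\ell=R/j\in[\ell_*/2,\ell_*]$. At most $j^2$ particles in $B$ are alone in their cells. If $\hat N_B>2j^2$, at least half of the particles in $B$ therefore share a cell. Translation invariance and Eq. (17) give

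$$
\langle\hat N_B\mathbf 1_{\hat N_B>2j^2}\rangle\le2C_1\ell^2n^2R^2\le snR^2/12 .
$$

On the joint spectrum of $\hat N_f\le\hat N_B$ we have

$$
\hat N_f^{1/2}\ge\frac{\hat N_f-\hat N_B\mathbf 1_{\hat N_B>2j^2}}{\sqrt2\,j}.
$$

Together with Eq. (16), this gives

$$
\frac{\langle\hat N_f^{1/2}\rangle}{R}\ge\frac{sn\ell}{12\sqrt2}\ge c's^{3/2}\sqrt n ,
$$

with $c'>0$ independent of $s$. On the other hand, $W=O(\sqrt n\ln n^{-1})$ uniformly for $T\le\tau T_0$. Hence $W/(AR)=O(n^{5/4}\ln n^{-1})=o(n)$, and Theorem 1 gives Eq. (14).

*Proof of (a), high temperature.* Consider the infinite-volume ideal gas at temperature $\tau T_0$ and chemical potential $-\alpha T_0$. As $n\to0$, its density divided by $n$ tends to $(6\tau^2/\pi^2)\,{\rm Li}_2(e^{-\alpha/\tau})$. This limit exceeds $\tau$ if $\alpha>0$ is small.

For $T\ge\tau T_0$, choose $\mu_1$ to give ideal density $\tau n$. The ideal density increases with both temperature and chemical potential, so $\mu_1<-\alpha T_0$. Thus $2gn_1^2/|\mu_1|=O(n^{3/2})$, which is less than $(\tau-1)n/2$ for small $n$. Parts (c) and (b) of Lemma 1 now bound $N_0$. ∎

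***Absence of a BKT phase.*** Read in the other direction, Theorem 1 limits the coherence of any state without a condensate. No small parameter is needed.

**Theorem 3.** Fix any $n>0$, $T>0$, $\delta>0$ and admissible $v$. Suppose that $\gamma\to\gamma_\infty$ pointwise along a sequence $L\to\infty$, and that $\gamma_\infty(\boldsymbol x)\to0$ as $|\boldsymbol x|\to\infty$. Then there is a constant $C$ such that, for large $r$,

$$
\frac1{\pi r^2}\int_{|\boldsymbol x|<r}\gamma_\infty(\boldsymbol x)\,d^2x\le C\left(\frac{\ln r}{r}\right)^{1/3}.\tag{18}
$$

In particular, $\gamma_\infty$ cannot decay as $r^{-\eta}$ with $0<\eta<1/3$.

*Proof.* Write $\langle\hat N_f\rangle=\int\gamma\chi$, where $\chi(\boldsymbol x)=\int f(\boldsymbol y)f(\boldsymbol y+\boldsymbol x)\,d^2y$. The function $\chi$ lies in $[0,1]$ and vanishes for $|\boldsymbol x|>\sqrt2R$. Equation (11) and dominated convergence give, for every fixed $R$,

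$$
\limsup N_0/L^2\le3R^{-2}\int\gamma_\infty\chi .
$$

Letting $R\to\infty$ shows that $N_0/L^2\to0$ along the sequence.

Next, $\chi(\boldsymbol x)\ge1-\frac12|\boldsymbol x|^2\int|\nabla f|^2\ge\frac13$ for $|\boldsymbol x|\le R/4$. For each $L$ choose $R=2^{-p}L\in[4r,8r)$. Since $\gamma\ge0$, we have $\int_{|\boldsymbol x|<r}\gamma\le3\langle\hat N_f\rangle$. Equations (8) and (13) give

$$
\frac{\langle\hat N_f\rangle}{R^2}\le\left(\frac{400^2\,\Xi W}{AR}\right)^{1/3}+o(1).
$$

As $\mu$ is bounded below, $W=O(\ln r)$, and Eq. (18) follows. ∎

A BKT phase requires $0<\eta\le1/4$. The intermediate phase proposed in Ref. [4] therefore does not exist in the thermodynamic limit of Eq. (2), however small $\delta>0$ is. This agrees with the prediction of Ref. [9] for classical spins.

***Relation to experiments.*** For $A=0.9$ eV·Å and $n=10^{10}\,{\rm cm}^{-2}$, the leading term of Eq. (15) is about 20 K. Our constants are not optimized, and we have not shown that this density lies in the range of Theorem 2(a). Theorem 3 holds at all densities. It allows BKT-like decay of the emitted light's coherence over a finite range of distances, but only as a crossover.

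The theorems concern the equilibrium model (2), which omits the upper branch and the valley form factors in the interaction. In the dilute limit, the admixture of the other valley at thermal momenta has weight $O(T^2/\delta^2)$. Its complex phases nevertheless invalidate the proof of Eq. (6), so we have not proved these results for the full two-valley Hamiltonian. Like Ref. [4], we also neglect radiative decay and retardation, which alter the dispersion inside the light cone [5].

In summary, interacting 2D excitons with the dispersion (1) form a true condensate at nonzero temperature. The transition approaches that of the ideal gas at low density and at weak coupling, and no BKT phase intervenes at any coupling. The proof uses positivity of the hopping and the small cost of measuring two modes, and it needs neither reflection positivity nor an assumed condensate. It leaves open the exact condensate fraction, the superfluid density and the order of the transition.

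---

## Supplemental Material

***Proof of Lemma 1.*** (a) Let $\mu_0<0$ give the ideal gas density $n$ on the torus. Write $\Omega_0[e]=T\sum_{\boldsymbol Q}\ln(1-e^{-\beta[e(Q)-\mu_0]})$. By Wick's theorem, $\langle V\rangle\le gn^2L^2$ in the ideal state.

Use that state as a trial state for $H$. The mean particle numbers agree, so $\mu$ may be replaced by $\mu_0$ on both sides:

$$
\sum_{\boldsymbol Q}(\epsilon-\mu_0)\langle\hat n_{\boldsymbol Q}\rangle+\langle V\rangle-TS(\rho)\le\Omega_0[\epsilon]+gn^2L^2 .
$$

Using $\rho$ as a trial state for the ideal gas with dispersion $\epsilon-d$ gives

$$
\sum_{\boldsymbol Q}(\epsilon-d-\mu_0)\langle\hat n_{\boldsymbol Q}\rangle-TS(\rho)\ge\Omega_0[\epsilon-d].
$$

Subtract the two inequalities. The derivative of $T\ln(1-e^{-\beta E})$ is the decreasing function $n_B(E)$, and $d(0)=0$. Hence $\Omega_0[\epsilon]-\Omega_0[\epsilon-d]\le\sum_{\boldsymbol Q\ne0}d\,n_B((1-\alpha)\epsilon)$, as required.

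(b) The corresponding bound for parabolic dispersion is well known [17]. Let $b(h)$ annihilate an orbital $h\ge0$, and put $h'=e^{-\beta\epsilon}h\ge0$. Dropping the interactions of one particle in the Trotter formula gives, as an inequality between kernels,

$$
b(h)e^{-\beta H}\le e^{\beta\mu}e^{-\beta H}b(h').
$$

For any orbital $\phi\ge0$, multiply by $b^\dagger(\phi)$ and take the trace:

$$
\langle b^\dagger(\phi)b(h)\rangle\le e^{\beta\mu}\big[\langle h'|\phi\rangle+\langle b^\dagger(\phi)b(h')\rangle\big].
$$

For $\mu<0$ the remainder vanishes on iteration. Thus $\gamma$ is bounded pointwise by the kernel of $\sum_{j\ge1}e^{j\beta(\mu-\epsilon)}$, the ideal density matrix. Evaluating at $\boldsymbol x=0$ and integrating over $\boldsymbol x$ give the two claims.

(c) The pressure $p(\mu)$ is convex, and $p'(\mu)$ is the density. Since $V\ge0$, we have $p(\mu_1)\le p_{\rm id}(\mu_1)$. The ideal state at $\mu_1$, used as a trial state, gives

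$$
p(\mu_1/2)\ge p_{\rm id}(\mu_1)+\tfrac12|\mu_1|n_1-gn_1^2 .
$$

By convexity, $p'(\mu_1/2)\ge n_1-2gn_1^2/|\mu_1|>n$. Hence $\mu<\mu_1/2$. ∎

***Proof of Eq. (17).*** We combine a cell argument of the kind used in Refs. [10,18] with the idea of spending mainly high-momentum kinetic energy [19]. With $a=1$, set

$$
d(Q)=\tfrac12\min\Big\{\epsilon(Q),\ \frac{\hbar^2}{2m}\big(Q^2+Q^4/n\big)\Big\}.
$$

Since $\epsilon\ge c(Q+Q^2)$ and $n^{-1/3}\le\ell\le n^{-1/2}$,

$$
d\ge c\,(Q^2+\ell^2Q^4)\ \text{ for }Q\le n^{1/3},\qquad d\ge c\,(Q+1/\ell)\ \text{ for }Q>n^{1/3}.\tag{S1}
$$

Fix the positions of all particles but one. Let $u(\boldsymbol x)$ be the wave function of the remaining particle and $U(\boldsymbol x)$ the potential of the others. Split $u=u_<+u_>$ at momentum $n^{1/3}$.

On a cell $Z$, the Sobolev embeddings $H^2\subset L^\infty$ and $H^{1/2}\subset L^4$ [20], rescaled from the unit square, give

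$$
\sup_{\boldsymbol x,\boldsymbol y\in Z}|u_<(\boldsymbol x)-u_<(\boldsymbol y)|^2\le C\int_Z\big(|\nabla u_<|^2+\ell^2|\nabla\nabla u_<|^2\big),
$$

$$
\|u_>\|_{L^4(Z)}^2\le C\iint_{Z\times Z}\frac{|u_>(\boldsymbol x)-u_>(\boldsymbol y)|^2}{|\boldsymbol x-\boldsymbol y|^3}+\frac C\ell\int_Z|u_>|^2 .
$$

The first line also uses the Poincaré inequality. Call the sum of the two left sides $X_Z$. By Eq. (3) with $\kappa=\infty$, the double integrals sum over cells to at most $4\pi\langle u_>|Q|u_>\rangle$. Equation (S1) therefore gives

$$
\sum_ZX_Z\le C\langle u|d|u\rangle,\qquad\|u_>\|^2\le C\ell\,\langle u|d|u\rangle .
$$

Suppose that $Z$ contains another particle. Choose a square $Y\subset Z$ of side $1/2$ containing that particle, so that $U\ge v_0$ on $Y$. Comparing $u_<$ with its mean over $Y$, and writing $u_<=u-u_>$ there, gives

$$
\sup_Z|u_<|^2\le C\Big(X_Z+\int_ZU|u|^2\Big).
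$$

Also $\int_Z|u|^2\le2\ell^2\sup_Z|u_<|^2+2\int_Z|u_>|^2$. Summing over the cells occupied by other particles,

$$
\sum_{Z\ \rm occupied}\int_Z|u|^2\le C\ell^2\langle u|d+U|u\rangle .
$$

Integrate over the fixed positions and sum over particles. This gives the operator inequality

$$
\hat N_{\rm sh}\le C\ell^2\Big[V+\sum_{\boldsymbol Q}d(Q)\hat n_{\boldsymbol Q}\Big].
$$

By Lemma 1(a) with $\alpha=1/2$, the bracket has expectation at most $[gn^2+C(T^4+T^6/n)]L^2$ for large $L$. Since $T\le T_0=O(\sqrt n)$, this is $O(n^2L^2)$, which proves Eq. (17). ∎
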